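\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{Def}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Pb}{\mathsf{P}}
\newcommand{\Eb}{\mathsf{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\zf}{\mathfrak{z}}
\newcommand{\gf}{\mathfrak{g}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A Closing Lemma for Minimal Surfaces in Hyperbolic Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the closed minimal surfaces of a closed hyperbolic three-manifold are dense among all of its minimal surfaces: every conformal minimal immersion of the disc is a smooth limit of uniformizations of closed minimal surfaces. No stability, completeness or curvature bound is assumed. In particular, every solution of the Gauss equation, including the unstable solutions of Huang and Lucia, is approximated on arbitrarily large balls by closed minimal surfaces in every closed hyperbolic three-manifold. The main step is a Runge theorem for the Gauss equation.
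\end{abstract}

\maketitle

\section{Introduction}

In a closed hyperbolic manifold the closed geodesics are dense among all geodesics. It is natural to ask whether closed minimal surfaces have the same property. Gromov \cite{Gro91} proposed to treat the space of all minimal surfaces of a manifold as an analogue of its geodesic flow, the closed ones being the periodic orbits. For convex surfaces of constant extrinsic curvature in $(0,1)$, Labourie \cite{Lab00} proved that the periodic orbits are dense. His theory rests on an asymptotic Plateau problem with unique solutions. Minimal surfaces, in contrast, can be highly unstable and are not determined by their boundaries.

Closed minimal surfaces are known to be plentiful. For generic metrics their union is dense \cite{IMN18}, but that result gives no control of their shape. In a closed hyperbolic three-manifold, the surfaces of Kahn and Markovic \cite{KM12} have minimal representatives with arbitrarily small principal curvatures \cite{Sep16}, and these approximate every totally geodesic plane (see \cite{Lab21}). Rao \cite{Rao23} showed that every quasi-Fuchsian group of genus two can be virtually approximated in every cocompact Kleinian group. As far as we know, no method has been available to approximate a general minimal disc.

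This paper settles the density question for closed hyperbolic three-manifolds, starting from Uhlenbeck's description of minimal surfaces. Let $S$ be a surface with a conformal structure $\sigma$ and complete hyperbolic metric $g_\sigma$, and let $\alpha$ be a holomorphic quadratic differential. Then $e^{2u}g_\sigma$ and $\operatorname{Re}\alpha$ are the fundamental forms of a minimal immersion of the universal cover $\tilde S$ into $\H^3$ exactly when the Gauss equation
\begin{equation}\label{ge}
\Delta u+1-e^{2u}-|\alpha|^2e^{-2u}=0
\end{equation}
holds. The Laplacian and the norm are those of $g_\sigma$. The linearized operator is
\[
L=-\Delta+2e^{2u}-2|\alpha|^2e^{-2u}.
\]
For closed $S$, the following is known.

\medskip
\noindent{\bf Theorem} \cite{Uhl83,HL12,HLT21}. {\it Given $\sigma$ and $\alpha\neq0$, there is $\tau_0>0$ such that the Gauss equation with data $(\sigma,t\alpha)$, $t\ge0$, is solvable exactly when $t\le\tau_0$. For $0<t<\tau_0$ it has a solution with $L>0$ and a second solution which is unstable.}
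\medskip

These solutions are realized in germs of hyperbolic manifolds, which need not extend to complete ones \cite{HL12,Tau04}. Our main result places all of them, approximately, in any given closed manifold. We write $\D$ for the unit disc, and identify it with $\H^2$ by the metric $e^{2\phi_0}|dz|^2$, where $e^{\phi_0}=2/(1-|z|^2)$.

\begin{theorem}\label{main}
Let $M$ be a closed hyperbolic three-manifold, and let $f:\D\to M$ be a conformal minimal immersion. Then there are closed Riemann surfaces $\D/\Pi_j$ and conformal minimal immersions $f_j:\D/\Pi_j\to M$ whose lifts to $\D$ converge to $f$, smoothly on compact sets.
\end{theorem}

A minimal surface in $M$ has curvature at most $-1$, so its universal cover is conformally $\D$. The theorem therefore applies to every minimal surface in $M$, complete or not. In Gromov's terms, the group $\PSL(2,\R)$ acts by reparametrization on the space of conformal minimal immersions $\D\to M$, and its compact orbits are dense. The theorem also applies to any solution of \eqref{ge}, after projecting its immersion from $\H^3$ to $M$. One cannot ask for more than approximation, since already a typical totally geodesic plane does not close up.

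The proof passes through a special class of solutions.

\begin{Def}
A solution $(u,\alpha)$ of \eqref{ge} is \emph{uniformly nondegenerate} if there is a constant $C$ such that $\sup|v|\le C\sup|Lv|$ for every bounded $C^2$ function $v$ on $\tilde S$.
\end{Def}

This condition is restrictive globally, but our second result shows that it is no restriction locally.

\begin{theorem}\label{runge}
Let $e^{2\phi}|dz|^2$ and $\operatorname{Re}(q\,dz^2)$ be the fundamental forms of a minimal immersion of a neighborhood of $\overline\D$ into $\H^3$. Then there are uniformly nondegenerate solutions $(u_j,\alpha_j)$ on closed hyperbolic surfaces, whose lifts to $\D$ satisfy
\[
\phi_0+u_j\to\phi,\qquad \alpha_j\to q\,dz^2
\]
smoothly on compact subsets of $\D$.
\end{theorem}

Solutions in this class can be realized on entire finite covers.

\begin{theorem}\label{real}
Let $M$ be a closed hyperbolic three-manifold. Let $(u,\alpha)$ be a uniformly nondegenerate solution on a closed surface $S$, and let $f:\tilde S\to\H^3$ be an associated minimal immersion. Then there are finite covers $S_j\to S$ and minimal immersions $f_j:S_j\to M$ with the following properties.
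\begin{enumerate}
\item The fundamental forms of $f_j$ differ from the lifts of $e^{2u}g_\sigma$ and $\operatorname{Re}\alpha$ by tensors that tend to zero uniformly, with all derivatives.
\item Suitable lifts $\tilde S\to\H^3$ of $f_j$ converge to $f$, smoothly on compact sets.
\end{enumerate}
\end{theorem}

Theorem \ref{real} applies to Uhlenbeck's stable solution for every $t<\tau_0$. We do not know whether its first conclusion holds for all the mountain pass solutions of \cite{HL12}. For those we obtain only the approximation on compact sets given by Theorem \ref{main}. Our closed surfaces are immersed, and we do not claim that they are incompressible.

To prove Theorem \ref{runge} we use the unknowns of the Donaldson functional \cite{GU07,HLT23}, viewed as a harmonic metric on a Higgs bundle \cite{Hit87}. In these unknowns even an unstable minimal surface obeys a maximum principle, which comes from an inequality of Simpson \cite{Sim88}. We add a rapid oscillation near the boundary of the given disc, which makes it complete and asymptotically totally geodesic. The oscillation is modelled on the L\'opez--Ros deformation \cite{LR91} and on the Riemann--Hilbert method of Alarc\'on and Forstneri\v c \cite{AF15}.

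For Theorem \ref{real} we must move the holonomy into $\pi_1(M)$ on a finite cover. This is known for free groups \cite{Bow09}, for Fuchsian groups \cite{KM12,KM15}, and for quasi-Fuchsian groups of genus two \cite{Rao23}. Our holonomies need not be discrete, so we give a direct argument. It takes the idea of gluing pairs of pants from Kahn and Markovic, and the passage from weights to a finite cover from Bowen.

\subsection*{Plan of the paper}
Section 2 recalls the Gauss equation and proves the comparison principle. In \S3.1 we solve a Dirichlet problem at infinity. In \S3.2 we approximate a given disc by complete ones, and in \S3.3 we deduce Theorem \ref{runge}. The holonomy is treated in \S3.4, and Theorems \ref{real} and \ref{main} are proved in \S3.5.

\section{Preliminaries}

\subsection{The Gauss equation}
A solution of \eqref{ge} determines its immersion $f:\tilde S\to\H^3$ up to isometry. Once the isometry is normalized, $f$ depends continuously on the solution. It is equivariant under a representation $\rho:\pi_1(S)\to\PSL(2,\C)$, called the holonomy, and its Jacobi operator is $e^{-2u}L$ \cite{Uhl83}.

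We use the Omori--Yau maximum principle on $\H^2$: if a $C^2$ function is bounded above, then along some sequence of points it tends to its supremum, its gradient tends to zero, and its Laplacian has nonpositive upper limit. For example, suppose that $S$ is closed and $L>0$, with first eigenfunction $v_1>0$. Applying the principle to $\pm v/v_1$ shows that the solution is uniformly nondegenerate.

\subsection{Hermitian metrics}
Write $\partial=\partial/\partial z$, $\db=\partial/\partial\bar z$ and $\Delta_0=4\partial\db$. A \emph{pair} $(\phi,\eta)$ on $\D$ consists of a real function $\phi$ and a complex function $\eta$. We attach to it
\begin{equation}\label{defect}
q=2e^{2\phi}\,\overline{\db\eta},\qquad
E_1=\Delta_0\phi-e^{2\phi}-|q|^2e^{-2\phi},\qquad
E_2=2e^{-\phi}\db q .
\end{equation}
Its \emph{defect} is $E=(|E_1|^2+|E_2|^2)^{1/2}$, and the pair is a \emph{solution} if $E=0$. This says that $q$ is holomorphic and that $u=\phi-\phi_0$ and $\alpha=q\,dz^2$ satisfy \eqref{ge}. Conversely, the fundamental forms of a minimal disc give a solution, because the first relation in \eqref{defect} can be solved for $\eta$.

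Solutions satisfy \emph{interior estimates}. Suppose that $\phi$ and $\eta$ are bounded on a disc. Testing $\Delta_0\phi\ge|q|^2e^{-2\phi}$ against a cutoff function bounds $q$ in $L^2$ on a smaller disc. Since $q$ is holomorphic, elliptic regularity then bounds all derivatives of $q$, $\phi$ and $\eta$ in the interior.

Let $(s,s')$ be a holomorphic frame of the trivial bundle $\D\times\C^2$, with $\det(s,s')=1$. The formula
\begin{equation}\label{herm}
|xs+ys'|_h^2=e^{\phi}|x+\eta y|^2+e^{-\phi}|y|^2
\end{equation}
identifies pairs with Hermitian metrics $h$ of determinant one. Put $\nabla=\partial+h^{-1}\partial h$ and $\Theta=4\db(h^{-1}\partial h)$. The endomorphism $\Theta$ is self-adjoint and trace free. A direct computation gives
\[
\nabla s=(\partial\phi)s+\tfrac12q\,(s'-\eta s).
\]
In particular,
\begin{equation}\label{phiq}
e^\phi=|s|_h^2,\qquad q=2\det(s,\nabla s).
\end{equation}
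Applying $\db$ to $\nabla s$, we find that in the orthonormal frame $e^{-\phi/2}s$, $e^{\phi/2}(s'-\eta s)$,
\begin{equation}\label{curv}
\Theta=e^{2\phi}\begin{pmatrix}1&0\\0&-1\end{pmatrix}
+\begin{pmatrix}E_1&\overline{E_2}\\E_2&-E_1\end{pmatrix}.
\end{equation}

\subsection{A comparison principle}
Let two pairs define metrics $h,h'$ in the same frame. Their \emph{distance} is the function $d\ge0$ given by
\[
2\cosh d=\tr(h^{-1}h')=2\cosh(\phi-\phi')+e^{\phi+\phi'}|\eta-\eta'|^2 .
\]
It is the hyperbolic distance between $(\eta,e^{-\phi})$ and $(\eta',e^{-\phi'})$ in the upper half-space.

\begin{lem}\label{ineq}
If the two pairs have defects $E$ and $E'$, then
\[
\Delta_0\log\cosh d\ \ge\ \tanh d\,\Big(\tfrac12(1-e^{-2d})e^{2\phi}-E-E'\Big).
\]
\end{lem}

\begin{proof}
The endomorphism $T=h^{-1}h'$ is self-adjoint for both metrics, with eigenvalues $e^{\pm d}$. From $\Theta'-\Theta=4\db(T^{-1}\nabla T)$ we get
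\[
\Delta_0\tr T=\tr\big(T(\Theta'-\Theta)\big)+4|T^{-1/2}\nabla T|^2 .
\]
Since $|\partial\tr T|^2\le\tr T\,|T^{-1/2}\nabla T|^2$, this gives Simpson's inequality
\[
\Delta_0\log\tr T\ge\frac{\tr\big(T(\Theta'-\Theta)\big)}{2\cosh d}.
\]
Insert \eqref{curv} for both metrics. The defect terms contribute at most $2(E+E')\sinh d$ to the numerator, in absolute value. Let $A$ and $B$ be the squared $h$-norms of the components of $s$ in the eigenspaces of $e^d$ and $e^{-d}$, so that $A+B=e^\phi$. The remaining terms contribute
\[
2\sinh d\,\big[(e^{2d}A^2-e^{-2d}B^2)-(A^2-B^2)\big].
\]
The bracket is at least $(1-e^{-2d})(A^2+B^2)\ge\frac12(1-e^{-2d})e^{2\phi}$.
\end{proof}

Let $\psi\in C^\infty(\partial\D,\C)$. We say that a pair has \emph{boundary value} $\psi$ if it lies at bounded distance from $(\phi_0,\eta_0)$, where $\eta_0\in C^\infty(\overline\D)$ extends $\psi$. The choice of extension does not matter.

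\begin{lem}\label{comp}
Let $(\phi,\eta)$ be a pair with defect $E$, and let $(\phi',\eta')$ be a solution with the same boundary value. Suppose that
\[
E\le\delta e^{2\phi}-\Delta_0w,
\]
where $0\le\delta\le\frac14$ and $w\ge0$ is a superharmonic $C^2$ function. Then $\log\cosh d\le w+2\delta$.
\end{lem}

\begin{proof}
The function $v=\log\cosh d-w$ is bounded above. By Lemma \ref{ineq},
\[
\Delta_0v\ge\tanh d\,\big(\tfrac12(1-e^{-2d})-\delta\big)e^{2\phi}.
\]
Suppose that $\sup v>2\delta$. Where $v$ is close to its supremum, $d\ge v$ exceeds $2\delta$ by a fixed amount. We have $\frac12(1-e^{-4\delta})\ge\delta$, and $\phi-\phi_0$ is bounded. So the hyperbolic Laplacian of $v$ has a positive lower bound there, contrary to the Omori--Yau principle.
\end{proof}

\section{Proof of main theorems}

\subsection{The Dirichlet problem at infinity}
We first construct a connected analytic family of complete minimal discs. Connectedness will give nondegeneracy for most members of the family.

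\begin{pro}\label{dir}
Let $\psi\in C^\infty(\partial\D,\C)$. For each $t\in\R$ there is a unique solution with boundary value $t\psi$. Let $(u_t,\alpha_t)$ be the corresponding solution of \eqref{ge} on $\H^2$, and let $L_t$ be its linearized operator. Then:
\begin{enumerate}
\item $u_t$ and $\alpha_t$ tend to zero at infinity, with all derivatives, in the hyperbolic metric;
\item $(u_t,\alpha_t)$ depends continuously on $t$, smoothly on compact sets;
\item for all $t$ outside a discrete set, $L_tv=0$ has no nonzero bounded solution.
\end{enumerate}
\end{pro}

\begin{proof}
Uniqueness is Lemma \ref{comp} with $\delta=0$ and $w=0$.

By prescribing its normal derivative, choose an extension $\eta_0$ of $\psi$ with $\db\eta_0=0$ on $\partial\D$. Write
\[
\phi=\phi_0+u,\qquad\eta=t\eta_0+e^{-\phi_0}\xi .
\]
The pair has boundary value $t\psi$ exactly when $u$ and $\xi$ are bounded. In these unknowns, $e^{-2\phi_0}(E_1,E_2)=0$ is an elliptic system whose principal part consists of positive multiples of $\Delta u$ and $\Delta\bar\xi$. Its coefficients are bounded with all hyperbolic derivatives. It therefore defines a real analytic map
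\[
\R\times C^{2,1/2}\to C^{0,1/2}
\]
between H\"older spaces of bounded functions on $\H^2$.

\emph{A priori bounds.} Let $t$ range over a bounded interval. Since $\db\eta_0=O(1-|z|)$, the pair $(\phi_0,t\eta_0)$ has defect at most $C(1-|z|^2)^{-1}$. Moreover
\[
-\Delta_0(1-|z|^2)^{1/2}\ge(1-|z|^2)^{-1}.
\]
By Lemma \ref{comp}, the distance from this pair to a solution with boundary value $t\psi$ satisfies $\log\cosh d\le C(1-|z|^2)^{1/2}$. Hence $u$ and $\xi$ are uniformly bounded and tend to zero at infinity. The interior estimates, applied on hyperbolic unit balls, bound all their derivatives. By interpolation these derivatives also tend to zero. As $|\alpha|=2e^{2u}|\db\eta|$, this proves (1).

\emph{The linearized system.} Let $W=(\dot\phi,\dot\eta)$ be a variation of a solution. Put $|W|^2=\dot\phi^2+e^{2\phi}|\dot\eta|^2$, and let $\dot E$ be the resulting variation of $(E_1,E_2)$. Apply Lemma \ref{ineq} to the solution and its perturbation by $\epsilon W$, divide by $\epsilon^2$, and let $\epsilon\to0$. We obtain
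\[
\tfrac12\Delta_0|W|^2\ge|W|\big(e^{2\phi}|W|-|\dot E|\big).
\]
Thus $\sup|W|\le\sup e^{-2\phi}|\dot E|$ whenever $|W|$ is bounded. The same estimate holds for the Dirichlet problem on each compact subdisc. That problem has index zero, so it is solvable. By exhaustion and the Schauder estimates, the linearization is an isomorphism $C^{2,1/2}\to C^{0,1/2}$.

\emph{Conclusion.} The set of $t$ for which a solution exists contains $0$, where $u=\xi=0$. It is open by the implicit function theorem and closed by the a priori bounds, so it is $\R$. By uniqueness and the analytic implicit function theorem, the solution is a real analytic curve in $C^{2,1/2}$. With the interior estimates this gives (2).

Finally, $L_t=-\Delta+2+V_t$, where $V_t$ vanishes at infinity, is real analytic in $t$ in the supremum norm, and $V_0=0$. The operators $(-\Delta+2)^{-1}V_t$ are compact on the space of bounded continuous functions. The analytic Fredholm theorem gives (3).
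\end{proof}

\subsection{Approximation by complete discs}
We now choose the boundary value so that the solution reproduces a given minimal disc.

\begin{pro}\label{osc}
Let $(\phi,\eta)$ be a solution on a neighborhood of $\overline\D$. Then there are $\psi_N\in C^\infty(\partial\D,\C)$ such that the solutions with boundary values $\psi_N$ converge to $(\phi,\eta)$, smoothly on compact subsets of $\D$.
\end{pro}

\begin{proof}
We build pairs with small defect and apply Lemma \ref{comp}. Constants in this proof do not depend on $N$.

Let $h$ be the metric of $(\phi,\eta)$ in the standard frame $(e_1,e_2)$. Choose a holomorphic function $\kappa$, smooth and nowhere zero on $\overline\D$, such that $|\kappa e_2|_h=1$ on $\partial\D$. One can take for $\log\kappa$ a holomorphic function whose real part is $-\log|e_2|_h$ on the circle. For large $N$ put
\[
n=2N+1,\qquad s_N=e_1+\sqrt{2n}\,z^N\kappa\,e_2,\qquad r=|z|,\qquad x=\sqrt{2n}\,r^N .
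\]
Let $(\phi_1,\eta_1)$ be the pair that represents the \emph{same} metric $h$ in the frame $(s_N,e_2)$, and let $q_1$ be its coefficient in \eqref{defect}. This pair is smooth on $\overline\D$.

Since $|\kappa e_2|_h^2=1+O(1-r)$, formula \eqref{phiq} gives
\begin{equation}\label{e1}
C^{-1}(1+x^2)\le e^{\phi_1}\le C(1+x^2),\qquad
|e^{2\phi_1}-x^4|\le C\big(1+x^3+(1-r)x^4\big).
\end{equation}
For $r\ge\frac12$ it also gives
\begin{equation}\label{e2}
|q_1|\le C(1+x^2+nx)\le C(1+nx).
\end{equation}
The endomorphism $\Theta$ does not depend on the frame, and it is bounded on $\overline\D$. So \eqref{curv}, applied in the new frame, gives
\begin{equation}\label{e3}
\Delta_0\phi_1-|q_1|^2e^{-2\phi_1}=O(1),\qquad e^{-\phi_1}\db q_1=O(1).
\end{equation}

Next let $\omega=-\log(1-r^{2n})$. Since $x^4=4n^2r^{2n-2}$, we have
\begin{equation}\label{e4}
\Delta_0\omega=x^4e^{2\omega},\qquad
|\db\omega|\le\frac{x^4}{4n}\,e^{\omega},\qquad
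0\le e^{2\omega}-1\le\frac{x^4}{2n^2}\,e^{2\omega}.
\end{equation}
Our approximate solution is $(\phi_2,\eta_1)$, where $\phi_2=\phi_1+\omega$. For fixed $N$ the function $\phi_2-\phi_0$ is bounded. Hence this pair has boundary value $\psi_N=\eta_1|_{\partial\D}$. On compact subsets of $\D$ it converges smoothly to $(\phi,\eta)$, so its defect $E$ tends to zero there.

Its coefficient in \eqref{defect} is $q_1e^{2\omega}$. By \eqref{e3} and \eqref{e4},
\begin{align*}
E_1&=O(1)-|q_1|^2e^{-2\phi_1}(e^{2\omega}-1)+(x^4-e^{2\phi_1})e^{2\omega},\\
E_2&=e^{\omega}\big(O(1)+4e^{-\phi_1}q_1\db\omega\big).
\end{align*}
For $r\ge\frac12$, the estimates \eqref{e1}, \eqref{e2} and \eqref{e4} give
\begin{align*}
|q_1|^2e^{-2\phi_1}(e^{2\omega}-1)&\le C(1+x^2)e^{2\omega},\\
e^{-\phi_1}|q_1\db\omega|&\le C(1+x^3)e^{\omega}.
\end{align*}
In that region we therefore have
\begin{equation}\label{e5}
E\le Ce^{2\omega}\big(1+x^3+(1-r)x^4\big),\qquad
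e^{2\phi_2}\ge C^{-1}e^{2\omega}(1+x^4).
\end{equation}

Fix $\delta\in(0,\frac14)$, and consider two regions separated by a level $x=T\ge1$. On $\{x\ge T\}$ we have $1-r\le\log(2n)/(2N)$. By \eqref{e5} we can choose $T$, depending only on $\delta$, so that $E\le\delta e^{2\phi_2}$ there for all large $N$. On $\{x\le T\}$ we have $e^\omega\le2$ for large $N$, so $E\le C(T)$.

It follows that the Lipschitz functions $(E-\delta e^{2\phi_2})_+$ have compact support, are uniformly bounded, and tend to zero pointwise. Their Green potentials $w_N$ on $\D$ therefore tend to zero uniformly. By Lemma \ref{comp}, the distance $d_N$ from $(\phi_2,\eta_1)$ to the solution with boundary value $\psi_N$ satisfies
\[
\log\cosh d_N\le w_N+2\delta .
\]
Since $\delta$ is arbitrary, $d_N\to0$ uniformly. The solutions thus converge to $(\phi,\eta)$ locally uniformly, and the interior estimates make the convergence smooth.
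\end{proof}

\subsection{Passing to closed surfaces}

\begin{proof}[Proof of Theorem \ref{runge}]
Apply Proposition \ref{osc}, and then replace each $\psi_N$ by $t\psi_N$, with $t$ close to $1$ and outside the discrete set of Proposition \ref{dir}. By a diagonal argument it suffices to approximate a solution $(u,\alpha)$ on $\H^2$ which tends to zero at infinity with all derivatives, and for which $L$ has no bounded kernel.

Since $|\alpha|\to0$ at infinity, dilation followed by Taylor truncation gives polynomial differentials $p_j$ with $\sup|p_j-\alpha|\to0$. They satisfy
\[
|p_j|(z)\le C_je^{-2\operatorname{dist}(0,z)}.
\]
Choose $R_j\to\infty$ with $C_je^{-R_j}\to0$. By residual finiteness there are cocompact torsion-free Fuchsian groups $\Pi_j$ whose quotients have injectivity radius greater than $2R_j$. Define
\[
\alpha_j=\sum_{\gamma\in\Pi_j}\gamma^*p_j,\qquad
\bar u_j=\sum_{\gamma\in\Pi_j}(\chi_ju)\circ\gamma .
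\]
Here $\chi_j$ is a cutoff function with uniformly bounded derivatives, equal to $1$ on $B(0,R_j-1)$ and supported in $B(0,R_j)$.

The orbit of $0$ is separated, and the area of a ball of radius $R$ is $O(e^R)$. So at any point $z$, the terms of $\alpha_j$ with $\operatorname{dist}(0,\gamma z)\ge R_j$ have total norm $O(C_je^{-R_j})$. At most one other term is present. Consequently $(\bar u_j,\alpha_j)$ satisfies \eqref{ge} up to an error that tends to zero in $C^1(\H^2)$. Moreover, if we recenter by isometries at any sequence of points, a subsequence of $(\bar u_j,|\alpha_j|)$ converges locally either to $(0,0)$ or to a translate of $(u,|\alpha|)$.

Let $\bar L_j$ be the linearized operator at $(\bar u_j,\alpha_j)$. We claim that, for large $j$,
\begin{equation}\label{unif}
\sup|v|\le C\sup|\bar L_jv|
\end{equation}
for all bounded $C^2$ functions $v$ on $\H^2$, with $C$ independent of $j$. Otherwise there are $v_j$ with $\sup|v_j|=1$ and $\sup|\bar L_jv_j|\to0$. Recenter at points where $|v_j|\ge\frac12$ and pass to a limit. We obtain a nonzero bounded solution of $Lv=0$ or of $(-\Delta+2)v=0$, and both are impossible.

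By \eqref{unif}, the operator $\bar L_j$ is injective on the closed surface $\H^2/\Pi_j$, and hence invertible there. The Schauder estimates bound its inverse $C^{0,1/2}\to C^{2,1/2}$ independently of $j$. The contraction principle then gives exact solutions $(u_j,\alpha_j)$ with $\|u_j-\bar u_j\|_{C^{2,1/2}}\to0$. Their linearized operators differ from $\bar L_j$ by uniformly small potentials, so they also satisfy \eqref{unif}, with constant $2C$. By elliptic regularity their lifts converge to $(u,\alpha)$ smoothly on compact sets.
\end{proof}

\subsection{Moving the holonomy into a lattice}
Let $G=\PSL(2,\C)$, with Lie algebra $\gf$. Let $\Gamma<G$ be a cocompact lattice, and give $X=\Gamma\backslash G$ its invariant probability measure $dx$. Let $S$ be a closed oriented hyperbolic surface, and let $\rho:\pi_1(S)\to G$ be a representation. For a finite cover $S'\to S$, we consider smooth maps $F:\tilde S\to X$ such that
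\begin{equation}\label{equiv}
F(\gamma y)=F(y)\rho(\gamma)^{-1}\qquad\text{for }\gamma\in\pi_1(S').
\end{equation}
These are the sections over $S'$ of a flat bundle with fiber $X$. The form $\theta_F=F^{-1}dF$ descends to $S'$, with values in the flat bundle $\Ad\rho$. We measure it with metrics lifted from $S$.

\begin{pro}\label{lattice}
Suppose that $\Ad\rho$ is irreducible over $\C$. Let $y_0\in\tilde S$, let $U\subset X$ be open and nonempty, and let $k\ge0$ and $\epsilon>0$. Then there are a finite cover $S'$ and a map $F$ satisfying \eqref{equiv}, such that $F(y_0)\in U$ and $\|\theta_F\|_{C^k}<\epsilon$.
\end{pro}

\begin{proof}
We construct random sections with small jumps on each pair of pants of a suitable decomposition. Their distributions will agree exactly along the cuffs, and this allows us to glue finitely many of them.

\medskip
\noindent{\bf Step 1: Two curves.}
Let $a$ be a simple closed geodesic. For each lift $e$ of $a$ to $\tilde S$, let $\zf_e\subset\gf$ be the subspace fixed by $\Ad\rho$ of the cyclic stabilizer of $e$. It is a nonzero complex subspace. The lifts are the edges of a dual tree, and we call a finite edge path without backtracking a \emph{string}.

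For a geodesic $\ell$ in $\tilde S$, let $V(\ell)$ be the sum of the $\zf_e$ over the lifts that cross $\ell$. Crossing is an open condition, and axes are dense among geodesics. So $\dim V(\ell)$ attains its maximum at the axis $\ell$ of a primitive element $b\in\pi_1(S)$. Choose a string $\Lambda$ along $\ell$ whose subspaces span $V(\ell)$. Each translate $b^j\Lambda$ spans $V(\ell)$ as well.

If $\gamma\in\pi_1(S)$ does not preserve $\ell$, consider the geodesic joining the attracting fixed points of $b$ and $\gamma b\gamma^{-1}$. For large $j$ it crosses all the lifts in $b^j\Lambda$ and in $\gamma b^j\Lambda$. By maximality, $\Ad\rho(\gamma)V(\ell)=V(\ell)$. This also holds if $\gamma$ preserves $\ell$. Hence $V(\ell)=\gf$.

By Scott's theorem \cite{Sco78}, the closed geodesic $b$ lifts to a simple closed curve in some finite cover. We replace $S$ by that cover and $a$ by its preimage, keeping the subspaces $\zf_e$. Thus $b$ is now simple and $a$ is a multicurve.

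\medskip
\noindent{\bf Step 2: Random jumps.}
Orient $a$, and fix a collar $a\times[-1,1]$ whose coordinate $s$ increases from left to right. Fix a smooth function $\chi(s)$ equal to $0$ near $-1$ and to $1$ near $1$.

Choose, equivariantly in $e$, a symmetric probability measure $m_e$ on $\zf_e$, with a smooth density that is positive at $0$ and has small support. Each $Z\in\zf_e$ defines a flat section of $\Ad\rho$ over a component of the collar. We take the supports so small that
\begin{equation}\label{small}
\|\chi'(s)Z\,ds\|_{C^k}<\epsilon/2\qquad\text{for }Z\in\operatorname{supp}m_e .
\end{equation}

Crossing $e$ moves a point $x\in X$ to $x\exp Z$, where $Z$ has law $m_e$. This defines a self-adjoint Markov operator preserving $dx$. A string defines the product of the operators of its edges.

For the string $\Lambda$, the map $(Z_1,\dots,Z_p)\mapsto\exp Z_1\cdots\exp Z_p$ is a submersion at $0$. So if the supports are small, the operator $Q$ of $\Lambda$ has a smooth kernel that is positive near the diagonal. As $X$ is connected, the maximum principle shows that $Q^*Q$ fixes only constants. Since $Q$ is compact, its norm $\lambda$ on $L^2$ functions of mean zero is less than $1$. Translates of $\Lambda$ give operators conjugate to $Q$ by right translations, and reversal gives the adjoint.

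Suppose that a string contains $j+2$ disjoint translates of $\Lambda$, in either direction. Use the first and last for their $L^1\to L^2$ and $L^2\to L^\infty$ bounds, and the others for their norm $\lambda$. We find that the string has a continuous kernel $K$ with $|K-1|\le C\lambda^j$. Call a string \emph{long} if $|K-1|\le\epsilon_0$, where $\epsilon_0$ is a small absolute constant fixed in Step 4. Any string containing a long one is long.

\medskip
\noindent{\bf Step 3: A pants decomposition.}
We claim that $S$ has a pants decomposition $c$, transverse to $a$, with the following two properties.
\begin{enumerate}
\item[(i)] In each pair of pants, the arcs of $a$ form three families of parallel arcs, one family joining each two boundary curves. They cut the pants into rectangles and two hexagons.
\item[(ii)] On each cuff, call a segment between consecutive points of $a$ a \emph{corner} if it is a side of a hexagon. The two corners coming from the left and the two coming from the right are distinct and alternate. The four strings between consecutive corners are long.
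\end{enumerate}

Start with any pants decomposition $c^0$. Form a train track $\tau$ with four branches crossing each cuff, numbered cyclically. On the left of the cuff they merge in the pairs $\{1,2\}$ and $\{3,4\}$, and on the right in the pairs $\{2,3\}$ and $\{4,1\}$. In each pair of pants, join the six merged ends by three branches, one between each two boundary curves.

The complementary regions of $\tau$ are trigons. The weights $1$ on the crossing branches and $2$ on the others show that $\tau$ is recurrent. The cuffs, slid across switches if necessary, meet every branch efficiently, so $\tau$ is transversely recurrent. Hence the positive weights on $\tau$ are coordinates on an open cone of measured laminations \cite{PH92}. Mapping class group orbits are dense among projective measured laminations \cite{FLP12}. After moving $c^0$ and $\tau$, we may thus assume that $b$ lies in this cone.

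Let $D$ be the Dehn twist about $b$. Then $\frac1nD^na\to i(a,b)\,b$, and $i(a,b)>0$. So for large $n$ the multicurve $D^na$ is carried by $\tau$, and all its weights tend to infinity. In its carried position it satisfies (i) with respect to $c^0$. The corners alternate, and the numbers of crossings between them are the weights of the four crossing branches. Let $c$ be the image of $c^0$ under a diffeomorphism isotopic to $D^{-n}$ that takes this representative to $a$.

It remains to see that the four strings are long. Each cuff of $c$ is represented by a word $g_1b^{\pm n}\cdots g_pb^{\pm n}$, with $p$ and the $g_i$ independent of $n$. By (i), its lifts cross $a$ without backtracking in the dual tree. One period of such a lift is therefore covered by a bounded number of segments, each of which has bounded length or lies on a translate of the axis of $b$. The four strings have lengths tending to infinity, so they contain arbitrarily many disjoint translates of $\Lambda$. This proves the claim.

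We fix such a $c$, and isotope it to meet the collar of $a$ in segments $\{\mathrm{pt}\}\times[-1,1]$.

\medskip
\noindent{\bf Step 4: Matching measures.}
Call the components of $S\setminus(a\cup c)$ \emph{sites}. A \emph{labeling} of a pair of pants assigns a horizontal section of the flat bundle to each of its sites, and a jump $Z\in\operatorname{supp}m_e$ to each of its arcs of $a$. In the universal cover the labels are points of $X$. We require that across each arc, the label on the right be the label on the left times $\exp Z$.

Labelings of a chain of adjacent sites are defined in the same way. A pair of pants contains three \emph{bands}, which are the chains from one hexagon to the other. The closed chain along a boundary curve is the union of two bands. Continuing labels horizontally across a cuff identifies the labelings of the closed chains on its two sides. All these spaces of labelings are compact.

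We now construct a probability measure $\mu_P$ on the labelings of each pair of pants $P$, such that the two measures induced on each cuff are equal, and each single label has law $dx$.

For a chain $I$ that is not closed, let $\Pb_I$ be the law in which the first label has law $dx$ and the jumps are independent with laws $m_e$. It is unchanged by reversing $I$, and it induces $\Pb_J$ on each subchain $J$. If $I$ is long, its two end labels have joint density $K_I$, with $|K_I-1|\le\epsilon_0$.

\emph{Bands.} Number the sites of a band $0,\dots,n$, and write $x_0,\dots,x_n$ for their labels. The band runs along two boundary curves. By (ii), each of them has exactly one corner from its other side in the interior of the band. Let these corners be at sites $i\le j$. Define
\[
\nu=\Big(1+\frac{1-K_{[0,n]}(x_0,x_n)}{K_{[0,i]}(x_0,x_i)\,K_{[j,n]}(x_j,x_n)}\Big)\Pb_{[0,n]} .
\]
The density is $1+O(\epsilon_0)$. The numerator has integral zero in each variable, so $\nu$ induces $\Pb_{[0,j]}$ and $\Pb_{[i,n]}$ on these two subchains. The pair $(x_0,x_n)$ has density $K_{[0,n]}+(1-K_{[0,n]})=1$ under $\nu$.

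\emph{Cuffs.} Let $z_1,\dots,z_4$ be the labels at the corners of a cuff, with indices modulo $4$. Let $I_l$ be the chain from $z_l$ to $z_{l+1}$, and write $K_l=K_{I_l}$. The four unions $I_l\cup I_{l+1}$ are the bands along the two sides of the cuff.

Define a measure $\beta$ on labelings of the cuff as follows. The $z_l$ are independent with law $dx$. Given them, the $I_l$ are labeled independently, according to $\Pb_{I_l}$ conditioned on its ends. The measure $\nu$ of the band $I_l\cup I_{l+1}$ has a density $f_l=1+O(\epsilon_0)$ with respect to the law induced by $\beta$. In terms of conditional expectations for $\beta$, the properties of $\nu$ read
\[
\Eb(f_l\mid I_l)=K_l,\qquad
\Eb(f_l\mid I_{l+1})=K_{l+1},\qquad
\Eb(f_l\mid z_l,z_{l+2})=1 .
\]
Give the cuff the measure
\[
\mu=\Big(1+\sum_{l=1}^4(f_l-K_l)\Big)\beta .
\]
Conditioning on $I_1\cup I_2$ turns $f_1,f_2,f_3,f_4$ into $f_1,K_2,1,K_1$, and it turns $K_1,K_2,K_3,K_4$ into $K_1,K_2,1,1$. So it turns the density of $\mu$ into $f_1$. By symmetry, $\mu$ induces $\nu$ on all four bands.

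\emph{Pants.} Define a measure $\beta_P$ as follows. The two hexagons have independent labels with law $dx$. Given these, the three bands are labeled independently, according to their measures $\nu$ conditioned on the ends. On a boundary curve, $\beta_P$ induces a measure of the form $f_lf_{l+2}\beta$.

The measures $\mu$ of the three boundary curves therefore have densities $h_1,h_2,h_3=1+O(\epsilon_0)$ with respect to the laws induced by $\beta_P$. Each $h_i$ depends on two bands, and its conditional expectation given either one is $1$. Put
\[
\mu_P=(h_1+h_2+h_3-2)\beta_P .
\]
Condition on the two bands of the first boundary curve. By conditional independence, $h_2$ and $h_3$ both become $1$, so the density becomes $h_1$. The same holds for the other boundary curves. Thus $\mu_P$ induces $\mu$ on each of them.

We fix $\epsilon_0$ so small that all the densities above are positive. The $\mu_P$ are then the required probability measures.

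\medskip
\noindent{\bf Step 5: Gluing.}
A labeling of $P$ defines a smooth section over $P$. Outside the collar of $a$, the section equals the label. In the collar of an arc with left label $x$ and jump $Z$, it equals $x\exp(\chi(s)Z)$. By \eqref{small}, its form $\theta$ has norm less than $\epsilon/2$. The same formulas extend the section to a fixed thin annulus around each boundary curve. There it depends only on the labeling of that cuff, and it does so continuously in $C^{k+1}$.

Partition the labelings of each cuff into finitely many Borel cells of small diameter. The \emph{type} of a labeling of $P$ is its triple of boundary cells. Give each type its $\mu_P$-measure as a weight, and discard the types of weight zero. By Step 4, for each cuff and each cell, the total weight arriving from the left equals the total weight arriving from the right. These are finitely many homogeneous linear equations with integer coefficients. They have a positive solution, so they have a positive integer solution.

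Take that many copies of each type, each copy carrying a labeling of its type. Glue their boundary curves in pairs, left to right, within each cell. The result is a closed surface which is a finite unbranched cover of $S$.

On the annulus around each glued curve we have two sections $F_1$ and $F_2=F_1\exp Y$. Here $Y$ is as small in $C^{k+1}$ as we wish, provided the cells are small. Interpolate between them by multiplying $Y$ by a fixed cutoff function. This gives a smooth section $F$ over the cover, with $\|\theta_F\|_{C^k}<\epsilon$.

Finally, choose a site whose closure contains the image of $y_0$, and a nonempty open set $U'$ with $\overline{U'}\subset U$. The label of that site has law $dx$. So we can give one of the copies a labeling in which this label, read at $y_0$, lies in $U'$. Let $S'$ be the component containing that copy, and choose the covering $\tilde S\to S'$ that sends $y_0$ into it. If the supports of the $m_e$ and the cells were chosen small enough, then $F(y_0)\in U$.
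\end{proof}

\subsection{Closed minimal surfaces}
Passing to the orientation cover if necessary, we write $M=\Gamma\backslash\H^3$, where $\Gamma<G$ is a torsion-free cocompact lattice. We may likewise assume that $S$ is oriented.

\begin{proof}[Proof of Theorem \ref{real}]
Let $\rho$ be the holonomy of $f$. We first check that $\Ad\rho$ is irreducible. Otherwise it preserves a complex line, since the Killing form is invariant. Then $\rho$ fixes a point at infinity or preserves a geodesic. Take a Busemann function in the first case, and the hyperbolic cosine of the distance to the geodesic in the second. The Hessian of this function has positive trace on every two-plane, so its restriction to the minimal surface has positive Laplacian. But its differential descends to the closed surface $S$, which contradicts the divergence theorem.

Fix $k\ge3$, $\epsilon>0$ and $y_0\in\tilde S$. Apply Proposition \ref{lattice}, with $U$ a small neighborhood of the identity coset. Lift $F$ to $\tilde F:\tilde S\to G$, with $\tilde F(y_0)$ close to the identity. There is a homomorphism $\rho':\pi_1(S')\to\Gamma$ such that
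\[
\tilde F(\gamma y)=\rho'(\gamma)\tilde F(y)\rho(\gamma)^{-1}.
\]
Let $\mathbf n$ be the unit normal of $f$. For a small function $w$ on $S'$, put
\[
f_w(y)=\tilde F(y)\cdot\exp_{f(y)}\big(w(y)\mathbf n(y)\big).
\]
This map is $\rho'$-equivariant, so it descends to a map $S'\to M$.

Near a point $y$, compose $f_w$ with the isometry $\tilde F(y)^{-1}$. This shows that the fundamental forms of $f_w$ at $y$ are smooth functions of the $2$-jet of $w$ and the $1$-jet of $\theta_F$. The coefficients of these functions are lifted from the compact surface $S$. In particular, for small $w$ and $\epsilon$, the map $f_w$ is an immersion whose mean curvature is
\[
-\tfrac12e^{-2u}Lw+R(w),
\]
where
\[
\|R(0)\|\le C\epsilon,\qquad
\|R(w)-R(w')\|\le C(\epsilon+\|w\|+\|w'\|)\,\|w-w'\| .
\]
Here $w$ is measured in $C^{k,1/2}$ and $R$ in $C^{k-2,1/2}$, and $C$ does not depend on $S'$.

By uniform nondegeneracy, $L$ is injective on $S'$, and hence invertible. The supremum estimate and the Schauder estimates bound its inverse $C^{k-2,1/2}\to C^{k,1/2}$, again independently of $S'$. For small $\epsilon$ the contraction principle gives $w$ with $\|w\|\le C\epsilon$ such that $f_w$ is minimal. It is smooth by elliptic regularity.

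The fundamental forms of $f_w$ are within $C\epsilon$ of those of $f$ in $C^{k-2}(S')$. On a fixed compact subset of $\tilde S$, the map $\tilde F$ is close to the identity, so $f_w$ is close to $f$. Let $k\to\infty$, let $\epsilon\to0$ fast enough, and let $U$ shrink to the identity coset. This proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $f(z)$ by $f(rz)$ with $r\uparrow1$, we may assume that $f$ is defined on a neighborhood of $\overline\D$. Lift it to $\tilde f:\D\to\H^3$.

Theorem \ref{runge} gives uniformly nondegenerate solutions on closed surfaces whose lifted fundamental forms converge to those of $\tilde f$. After normalization by isometries, their immersions $\D\to\H^3$ converge to $\tilde f$ smoothly on compact sets. Apply Theorem \ref{real} to each of them and take a diagonal sequence. We obtain minimal immersions $\hat f_j:\D\to M$, each invariant under a cocompact torsion-free Fuchsian group $\hat\Pi_j$, which converge to $f$ smoothly on compact sets.

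By Theorem \ref{real}(1), we can arrange that the Beltrami coefficients of their induced metrics tend to zero uniformly, with all hyperbolic derivatives. Let $w_j:\D\to\D$ be the solutions of these Beltrami equations that fix $0$ and $1$. They converge to the identity, smoothly on compact sets. The maps $f_j=\hat f_j\circ w_j^{-1}$ are conformal minimal immersions, invariant under the cocompact Fuchsian groups $\Pi_j=w_j\hat\Pi_jw_j^{-1}$, and they converge to $f$.
\end{proof}

\end{document}
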